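\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\tail}{\operatorname{tail}}
\newcommand{\head}{\operatorname{head}}
\newcommand{\Cov}[1]{\ensuremath{#1}\textsc{-Cover}}
\newcommand{\CSP}{\operatorname{CSP}}
\newcommand{\F}{\mathbb F_2}
\newcommand{\one}{\mathbf 1}

\title{How Hard Is It to Recognize the Covers of a Fixed Graph?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph $G$ covers a graph $H$ if it has a homomorphism to $H$ that is bijective around every vertex. In 1991, Abello, Fellows and Stillwell asked for the complexity of recognizing the covers of a fixed graph $H$. We prove a dichotomy for all connected $H$, with loops, parallel edges, semi-edges and colors allowed: the problem is in P or NP-complete, according to a decidable criterion. We also settle two related conjectures. The Strong Dichotomy Conjecture of Bok et al.\ holds for all targets without semi-edges, but fails in general unless $\mathrm P=\mathrm{NP}$. Kratochv\'il's conjecture on stronger graphs is true. Our main tool is a linear-algebraic way of forcing identifiers that are pulled back from $H$ to collide.
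\end{abstract}

\section{Introduction}

A covering of a graph $H$ by a graph $G$ is a homomorphism from $G$ to $H$ that is bijective around every vertex. Coverings originate in topology, and they describe what local computation cannot see. Anonymous distributed algorithms behave in the same way on a graph and on its covers~\cite{Angluin}, and so does color refinement. Conversely, two connected graphs that receive the same colors under color refinement have a common finite cover~\cite{Leighton}.

Deciding whether $G$ covers $H$ is NP-complete when both graphs are part of the input~\cite{Bodlaender}. Abello, Fellows and Stillwell~\cite{AFS} introduced the problem \Cov{H}, in which the target $H$ is fixed, and raised the following question.
\begin{itemize}
\item[(*)] \emph{For which graphs $H$ is \Cov{H} solvable in polynomial time, and for which is it NP-complete?}
\end{itemize}
The corresponding question has been answered for ordinary homomorphisms~\cite{HN} and for locally surjective ones~\cite{FP}. For coverings, answers have been obtained one family of targets at a time. The problem is NP-complete for simple regular graphs of degree at least three~\cite{KPTregular,FK}. Classifications exist for simple graphs with at most six vertices~\cite{KPTsmall} and for multigraphs with two or three vertices~\cite{KPTcolored,KTT}. In the presence of semi-edges, they exist for graphs with at most two vertices~\cite{BFHJK}, for graphs whose color refinement classes have size at most two~\cite{BFJKS}, and for regular trees~\cite{BFJK}. To our knowledge, no dichotomy was known even for all simple targets.

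Two conjectures have grown out of this work. The first is the \emph{Strong Dichotomy Conjecture} of Bok, Fiala, Jedli\v ckov\'a, Kratochv\'il and Rz\k{a}\.zewski~\cite{BFJKR}. It states that, for every $H$, the problem \Cov{H} is either in P for arbitrary inputs or NP-complete for simple inputs.

The second concerns the role of simple graphs. Call $A$ \emph{stronger} than $H$ if every simple cover of $A$ also covers $H$. Kratochv\'il conjectured that a graph $A$ without semi-edges is stronger than $H$ only if $A$ itself covers $H$. Kratochv\'il and Nedela~\cite{KN} verified this for cubic one-vertex graphs $H$ and for small cubic graphs $A$.

Our approach has a parallel in the work of Soeteman, Benedikt, Grohe and ten Cate~\cite{SBGC} on graph neural networks with node identifiers. They give the vertices of $H$ distinct \emph{keys} and pull these back along a covering. The keys then collide, but every sum over a neighborhood keeps its value. Together with Leighton's common covers, this limits what a continuous network can gain from identifiers.

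Our argument also uses common covers, but runs in the opposite direction. The preservation of neighborhood sums is a system of linear equations in the pulled-back keys. We construct covers in which a linear combination of these equations says that two given vertices have the same key. This provides an equality gadget for every target. The closest earlier gadgets are the multicovers of Kratochv\'il, Proskurowski and Telle~\cite{KPTregular}, whose analysis uses counting arguments for special classes of targets.

\subsection*{Contributions}

We answer (*) for every connected target. After a standard reduction, the target either has maximum degree at most two or has minimum degree at least three. We divide targets of the second kind into \emph{wild} and \emph{tame} ones by a local condition. Table~\ref{tab:summary} gives the outcome.

\begin{table}[h]
\centering
\caption{The complexity of \Cov{H}. Here $\Gamma_H$ and $\Gamma_H^+$ are explicit relational structures on $V(H)$, and $g\ge3$ is any constant.}
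\label{tab:summary}
\smallskip
\begin{tabular}{lll}
\toprule
Reduced target & Arbitrary inputs & No semi-edges, or girth $\ge g$\\
\midrule
Maximum degree $\le2$ & in P & in P\\
Wild (Thm.~\ref{thm:wild}) & NP-complete & NP-complete\\
Tame (Thm.~\ref{thm:tame}) & equivalent to $\CSP(\Gamma_H^+)$ & equivalent to $\CSP(\Gamma_H)$\\
\bottomrule
\end{tabular}
\end{table}

Our main conclusions are as follows.
\begin{itemize}
\item For every connected $H$, the problem \Cov{H} is in P or NP-complete (Theorem~\ref{thm:main}). For tame targets, this uses the dichotomy theorem of Bulatov and Zhuk for constraint satisfaction problems.
\item If \Cov{H} is NP-complete for inputs without semi-edges, then it is NP-complete for simple graphs of arbitrarily large girth.
\item The Strong Dichotomy Conjecture holds for every connected target without semi-edges (Corollary~\ref{cor:strong}). Unless $\mathrm P=\mathrm{NP}$, it fails for an uncolored target with $28$ vertices (Theorem~\ref{thm:counter}).
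\item Kratochv\'il's conjecture holds (Corollary~\ref{cor:stronger}).
\end{itemize}

\subsection*{Outline}
Section~\ref{sec:prelims} fixes notation, and Section~\ref{sec:tools} collects standard tools. Section~\ref{sec:keys} constructs the gadgets, and Section~\ref{sec:dichotomy} derives the classification. Section~\ref{sec:further} comments on its scope. Proofs are in the appendix.

\section{Preliminaries}\label{sec:prelims}

\subsection{Graphs and Coverings}

A \emph{graph} $G$ has a finite nonempty set $V(G)$ of vertices, a finite set of \emph{darts}, a map $\tail$ from darts to vertices, and an involution $d\mapsto\bar d$ that \emph{pairs} the darts. We put $\head(d)=\tail(\bar d)$. The set of darts with tail $v$ is $D(v)$, and its size is the \emph{degree} of $v$. Vertices and darts carry colors. Uncolored graphs use a single color, and a directed edge can be represented by giving its two darts different colors.

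An \emph{edge} is a set $\{d,\bar d\}$. It is a \emph{semi-edge} if $d=\bar d$, and a \emph{loop} if $d\ne\bar d$ and $\head(d)=\tail(d)$. Loops and pairs of parallel edges count as cycles of lengths one and two. A graph has \emph{girth at least $g$} if it has no semi-edges and no cycles shorter than $g$. It is \emph{simple} if it has girth at least three.

A \emph{covering} $f\colon G\to H$ maps vertices to vertices and darts to darts, preserves colors, commutes with the pairing, and maps each $D(v)$ bijectively onto $D(f(v))$. The problem \Cov{H} asks whether a given graph, not necessarily connected, has a covering to $H$. Throughout, $H$ is a fixed \emph{connected} graph. Reductions are polynomial-time many-one reductions.

\subsection{Types}

Color refinement repeatedly replaces the color of each vertex $v$ by a pair. The pair consists of the current color of $v$ and the multiset, over $d\in D(v)$, of the triples of colors of $d$, $\bar d$ and $\head(d)$. A \emph{block} is a maximal set of vertices of $H$ that have the same color in every round.

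A graph $G$ is \emph{$H$-typed}, or just \emph{typed}, if each of its vertices has the same sequence of colors as some vertex of $H$. We then say that the vertex belongs to the corresponding block. The \emph{type} of a dart $d$ consists of the colors of $d$ and $\bar d$ and the blocks of its tail and head. For a type $t$, let $B_t$ be the tail block and let $\bar t$ be the type of the reversed darts. The type is \emph{symmetric} if $t=\bar t$. We write $D_t(v)$ for the set of $t$-darts in $D(v)$.

We use the following standard facts. In a typed graph, every vertex belonging to $B_t$ has the same number $m_t$ of $t$-darts. Conversely, an assignment of blocks that gives every vertex the right color and the right number of darts of each type makes a graph typed, with these blocks. Whether a graph is typed can be decided in polynomial time. Coverings preserve the sequences of colors, so every cover of a typed graph is typed, and coverings preserve blocks and types. Finally, counting darts in $H$ gives
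\begin{equation}\label{eq:count}
|B_t|\,m_t=|B_{\bar t}|\,m_{\bar t}.
\end{equation}

For symmetric $t$, a \emph{$t$-component} is a connected component of the subgraph formed by the $t$-darts and their tails. A symmetric type with $m_t=2$ is called \emph{cyclic}. Its components are cycles, called \emph{$t$-cycles}, and \emph{open paths}, that is, paths with a semi-edge at each end. A single vertex with two semi-edges is an open path.

\paragraph{Switching.}
Let $d,e$ be darts of the same type on different edges, neither of which is a semi-edge. To \emph{switch} $d$ and $e$ is to pair $d$ with $\bar e$ and $e$ with $\bar d$. Bars always refer to the pairing before any switches. Switching preserves being typed. A covering $f$ with $f(d)=f(e)$ remains a covering after the switch.

\subsection{Constraint Satisfaction}

For a finite relational structure $\Gamma$, the problem $\CSP(\Gamma)$ asks whether a given conjunction of atomic formulas is satisfiable in $\Gamma$. A \emph{Siggers polymorphism} is a homomorphism $s\colon\Gamma^4\to\Gamma$ with $s(a,r,e,a)=s(r,a,r,e)$ for all $a,r,e$.

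\begin{theorem}[Bulatov~\cite{Bulatov}, Zhuk~\cite{Zhuk}; see \cite{BKW} for this form of the criterion]\label{thm:BZ}
$\CSP(\Gamma)$ is in P if $\Gamma$ has a Siggers polymorphism, and it is NP-complete otherwise.
\end{theorem}

Every finite $\Gamma$ has an idempotent endomorphism onto a \emph{core}, which is an induced substructure all of whose endomorphisms are automorphisms. The CSP of the core, expanded by all singleton unary relations, reduces to $\CSP(\Gamma)$~\cite{BJK}. Adding a relation that is defined using conjunction and existential quantification does not make a CSP harder.

\section{Standard Tools}\label{sec:tools}

The results in this section are known, or are small variants of known results. We prove the variants in the appendix.

\subsection{Obedient Maps}

For $x\in B_t$, let $N_t(x)$ be the multiset of heads of the darts in $D_t(x)$. Let $G$ be typed. A block-preserving map $h\colon V(G)\to V(H)$ is \emph{obedient at $v$} if, for each type $t$ at $v$, the values $h(\head(d))$ for $d\in D_t(v)$ form the multiset $N_t(h(v))$. It is \emph{obedient} if this holds at every vertex. The vertex map of a covering is obedient.

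For symmetric $t$ and $x\in B_t$, let $G_{x,t}$ be the graph on $h^{-1}(x)$ formed by the $t$-darts with both ends in this set. Let $H_{x,t}$ consist of $x$ and the $t$-darts from $x$ to itself.

\begin{lemma}[cf.~\cite{KPTcolored,BFHJK}]\label{lem:obedient}
Let $h$ be obedient.
\begin{enumerate}
\item[(a)] All fibers $h^{-1}(x)$ have the same size.
\item[(b)] The map $h$ extends to a covering if and only if $G_{x,t}$ covers $H_{x,t}$ for all symmetric $t$ and all $x\in B_t$.
\end{enumerate}
\end{lemma}

Let $F(b,c)$ be the one-vertex graph with $b$ semi-edges and $c$ loops.

\begin{theorem}[\cite{BFHJK}]\label{thm:onevertex}
\Cov{F(b,c)} is NP-complete for simple inputs if $b\ge2$ and $b+c\ge3$. Otherwise it is in P for arbitrary inputs.
\end{theorem}

\subsection{Common Covers}

We need Leighton's theorem with control over the darts at one vertex.

\begin{lemma}[cf.~\cite{Leighton,Neumann}]\label{lem:leighton}
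Let $v$ and $v'$ be vertices of typed graphs $G$ and $G'$ that belong to the same block, and let $\pi\colon D(v)\to D(v')$ be a type-preserving bijection. One can compute in polynomial time a graph $X$, a vertex $u$, and coverings $p\colon X\to G$ and $p'\colon X\to G'$ such that $p(u)=v$, $p'(u)=v'$, and $p'=\pi\circ p$ on $D(u)$. Moreover:
\begin{enumerate}
\item[(a)] If $d\in D(v)$ and $\pi(d)$ are semi-edges, then so is the dart at $u$ above $d$.
\item[(b)] If $t$ is cyclic and $v,v'$ lie on odd $t$-cycles, we may require that $u$ lies on an odd $t$-cycle.
\end{enumerate}
\end{lemma}

\begin{lemma}[cf.~\cite{Otto}]\label{lem:girth}
For every $g$, every graph is the image of a covering from a graph of girth at least $g$.
\end{lemma}

\subsection{Vertices of Small Degree}

The next two lemmas are a version of the degree reduction in~\cite{KPTcolored}.

\begin{lemma}[Pruning]\label{lem:prune}
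There is a connected graph $H'$, of minimum degree at least two or maximum degree at most one, and a bijection $G\mapsto G'$ between the $H$-typed and the $H'$-typed graphs, up to isomorphism, that sends $H$ to $H'$. It is computable in polynomial time in both directions, and $G_1$ covers $G_2$ if and only if $G_1'$ covers $G_2'$. Apart from colors, $G$ arises from $G'$ by attaching trees.
\end{lemma}

If $H'$ has maximum degree at most two, then \Cov{H} is in P, because a covering from a connected graph to $H'$ is determined by the image of one dart. In all other cases we apply the following lemma to $H'$, and call the result the \emph{reduced form} of $H$.

\begin{lemma}[Smoothing]\label{lem:smooth}
Let $H$ have minimum degree at least two and maximum degree at least three. There is a connected graph $H^*$ of minimum degree at least three such that \Cov{H} and \Cov{H^*} reduce to each other. Both reductions preserve the absence of semi-edges, and the reduction to \Cov{H} preserves having girth at least $g$. If $H$ has no semi-edges, then neither has $H^*$.
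\end{lemma}

\section{Forcing Keys to Collide}\label{sec:keys}

The following example shows how neighborhood sums can force two keys to be equal.

\begin{example}
Give the vertices of a triangle distinct real keys with sum zero. Map a path $v_0,\dots,v_6$ to the triangle, obediently at the five inner vertices, and let $k_i$ be the key pulled back to $v_i$. The sums $E_i=k_{i-1}+k_i+k_{i+1}$ vanish for $1\le i\le5$. Hence
\[
k_0-k_6=E_1-E_2+E_4-E_5=0 .
\]
Thus, if a vertex of a $6$-cycle is split in two, the remaining vertices force its two halves to have the same image.
\end{example}

We now construct such a linear combination for every $H$ of minimum degree at least two. We work over $\F$, with the unit vectors as keys. A linear form in the key of a vertex belonging to block $B$ is then just a function $B\to\F$.

\subsection{Rigid Vertices}

\begin{definition}[Balanced weighting]\label{def:weighting}
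A \emph{balanced weighting} of a typed graph assigns to each $t$-dart $d$ a function $\eta_d\colon B_{\bar t}\to\F$, subject to two conditions.
\begin{enumerate}
\item All darts in $D_t(v)$ have the same weight, denoted $\eta_{v,t}$.
\item For every vertex $v$, and every $x\in V(H)$ in the block of $v$,
\[
\sum_{d\in D(v)}\eta_{\bar d}(x)=\sum_t\ \sum_{y\in N_t(x)}\eta_{v,t}(y),
\]
where $t$ ranges over the types at $v$.
\end{enumerate}
\end{definition}

Write $\one_x$ for the indicator function of $x$ on its block.

\begin{definition}[Good vertex]
Let $u$ be a vertex of a typed graph $X$, belonging to block $B$.
\begin{itemize}
\item It is \emph{universal} if, for all $x\in B$, every type-preserving bijection $D(u)\to D(x)$ extends to a covering $X\to H$.
\item It is \emph{rigid} if, for all $x\in B$ and all distinct $\delta,\delta'\in D(u)$, there is a balanced weighting with $\eta_\gamma=0$ for all $\gamma\in D(u)$, with $\eta_{\bar\delta}=\eta_{\bar\delta'}=\one_x$, and with $\eta_{\bar\gamma}=0$ for all other $\gamma\in D(u)$.
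\item It is \emph{good} if it is universal and rigid.
\end{itemize}
\end{definition}

Universality is the multicover property of~\cite{KPTregular}. Coverings compose, and balanced weightings pull back along coverings. Hence every vertex above a good vertex is good.

Let $X$ be simple. A typed graph $G$ \emph{contains $X-u$} if it contains all vertices of $X$ other than $u$, with their darts and types, and pairs these darts as in $X$, with one exception: the darts $\bar\delta$ with $\delta\in D(u)$ may be paired with any darts of $G$. We call the heads in $G$ of these darts $\bar\delta$ the \emph{ends} of $X-u$.

\begin{lemma}[Collision]\label{lem:collision}
Let $X$ be simple, let $u$ be rigid, and let $G$ contain $X-u$. Then every obedient map on $G$ sends all ends of $X-u$ to the same vertex.
\end{lemma}

The main technical result is that good vertices always exist.

\begin{theorem}\label{thm:good}
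Let $H$ have minimum degree at least two. For every typed graph $G$, every $v\in V(G)$ and every $g$, some cover of $G$ of girth at least $g$ has a good vertex above $v$.
\end{theorem}

The proof takes all solutions of the balance condition at a single vertex, with uniform multiplicities. Since they form a vector space, the labels on the darts are uniformly distributed, and the solutions can be glued into a finite graph. Gluing by uniform measures is used in a similar way in Woodhouse's proof of Leighton's theorem~\cite{Woodhouse}.

\subsection{Inputs of Large Girth}

As a first application, we can remove short cycles from an input without changing the answer. The result is an analogue for coverings of the sparse incomparability lemma for homomorphisms~\cite{NR}.

\begin{theorem}\label{thm:sparse}
Let $H$ have minimum degree at least two, and fix $g\ge3$. Given a typed graph $A$ without semi-edges, one can compute in polynomial time a cover $\widetilde A$ of $A$, of girth at least $g$, that covers $H$ if and only if $A$ covers $H$.
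\end{theorem}

This implies Kratochv\'il's conjecture.

\begin{corollary}\label{cor:stronger}
Let $A$ and $H$ be connected graphs, where $A$ has no semi-edges. If every connected simple cover of $A$ covers $H$, then $A$ covers $H$.
\end{corollary}

\subsection{Simulating Constraints}

As a second application, we simulate constraint satisfaction problems. In this subsection, $H$ has minimum degree at least three.

\begin{definition}[Gadget]
Let $R\subseteq B_1\times\dots\times B_k$, where the $B_i$ are blocks. A \emph{gadget} for $R$ is a typed graph $Y$ with darts $\delta_1,\dots,\delta_k$, its \emph{ports}. The ports lie on distinct edges that are not semi-edges, and the tail $w_i$ of $\delta_i$ belongs to $B_i$. We require:
\begin{enumerate}
\item Every tuple of $R$ is $(f(w_1),\dots,f(w_k))$ for some covering $f\colon Y\to H$.
\item If a typed graph $G$ contains $Y$, except that the darts $\delta_i,\bar\delta_i$ may be paired differently, then $(f(w_1),\dots,f(w_k))\in R$ for every covering $f\colon G\to H$.
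\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:simulate}
Let $\Gamma$ be a structure on $V(H)$ each of whose nonempty relations has a gadget. Then $\CSP(\Gamma)$ reduces to \Cov{H}. If the gadgets have no semi-edges, then the reduction produces graphs without semi-edges.
\end{theorem}

We use the following relations. For $0\le k\le m_t$, let $R_{t,k}$ consist of all $(x,y_1,\dots,y_k)$ such that $x\in B_t$ and $y_1,\dots,y_k$ are the heads of $k$ distinct $t$-darts at $x$. Let $R'_t$ be the projection of $R_{t,m_t}$ that omits $x$. For cyclic $t$, let $O_t$ be the set of vertices of $H$ on odd $t$-cycles, and let $S_t$ be the set of vertices of $H$ with a semi-edge of type $t$.

\begin{lemma}\label{lem:gadgets}
The relations $R'_t$ and $O_t$ have gadgets without semi-edges. So does $R_{t,k}$, whenever $k$ is smaller than the degree of the vertices in $B_t$. The relations $S_t$ have gadgets.
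\end{lemma}

\section{The Dichotomy}\label{sec:dichotomy}

Two examples illustrate the cases that can occur.

\begin{example}
Let $H$ consist of two vertices joined by three edges. Its covers are the bipartite cubic graphs, so \Cov{H} is in P. If instead the two vertices are joined by one edge and each carries a loop, then the problem is NP-complete~\cite{AFS}. In the second graph, the three darts at a vertex have the same type but do not all have the same head.
\end{example}

\begin{example}
Let $H$ be a red cycle with a blue loop at each vertex. Now every $m_t$ equals two. If the cycle has length four, obedience is a system of linear equations over $\F^2$. If it has length five, obedience lets us express the NP-complete problem of mapping a graph homomorphically to a $5$-cycle. By Theorem~\ref{thm:tame} below, the first target is easy and the second is hard.
\end{example}

\begin{definition}[Wild and tame]
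Let $H$ have minimum degree at least three. It is \emph{wild} if, for some type $t$ with $m_t\ge3$ and some $x\in B_t$, the set $D_t(x)$ contains two darts with different heads or contains two semi-edges. Otherwise it is \emph{tame}.
\end{definition}

\subsection{Wild and Tame Targets}

\begin{theorem}\label{thm:wild}
If $H$ is wild, then \Cov{H} is NP-complete for inputs without semi-edges.
\end{theorem}

For tame $H$, let $\Gamma_H$ be the structure on $V(H)$ with the relations $R_{t,\min(m_t,2)}$ for all types $t$ and $O_t$ for all cyclic types $t$. Let $\Gamma_H^+$ be its expansion by the relations $S_t$.

\begin{theorem}\label{thm:tame}
Let $H$ be tame.
\begin{enumerate}
\item[(a)] \Cov{H} and $\CSP(\Gamma_H^+)$ reduce to each other.
\item[(b)] \Cov{H} for inputs without semi-edges and $\CSP(\Gamma_H)$ reduce to each other.
\item[(c)] If no cyclic type has both a loop and a semi-edge in $H$, then \Cov{H} for arbitrary inputs reduces to $\CSP(\Gamma_H)$.
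\end{enumerate}
\end{theorem}

Combining these results gives our answer to (*).

\begin{theorem}\label{thm:main}
Let $H$ be any connected graph, and let $g\ge3$.
\begin{enumerate}
\item[(a)] \Cov{H} is in P or NP-complete.
\item[(b)] \Cov{H} is in P for all inputs without semi-edges, or it is NP-complete for simple inputs of girth at least $g$.
\end{enumerate}
\end{theorem}

\subsection{The Strong Dichotomy Conjecture}

Theorem~\ref{thm:main}(b) shows that loops and parallel edges in the input never affect the complexity. For most targets, semi-edges do not affect it either.

\begin{corollary}\label{cor:strong}
The Strong Dichotomy Conjecture holds for every connected $H$ without semi-edges. More generally, it holds for connected $H$ unless the reduced form of $H$ is tame and has a cyclic type with both a loop and a semi-edge.
\end{corollary}

The exception is necessary. Let $\ell_1,\ell_2,\ell_3$ be the nonzero linear forms on $\F^2$. Build an uncolored graph $H_0$ from the four vertices $\F^2$ as follows. For $i=1,2,3$, join each pair $\{x,y\}$ with $\ell_i(x)\ne\ell_i(y)$ by a new path with $i$ inner vertices. Put a loop at $0$, and put two semi-edges at each of the three nonzero vectors. This graph has $28$ vertices.

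\begin{theorem}\label{thm:counter}
\Cov{H_0} is NP-complete, but it is in P for inputs without semi-edges. Hence the Strong Dichotomy Conjecture is false unless $\mathrm P=\mathrm{NP}$.
\end{theorem}

Inputs without semi-edges can only impose linear equations. A semi-edge can also require a vector to be nonzero.

\section{Further Aspects}\label{sec:further}

\subsection{Testing the Criterion}

The reduced form of $H$, its wildness, and the structures $\Gamma_H$ and $\Gamma_H^+$ are all computable from $H$. The existence of a Siggers polymorphism can be tested by exhaustive search. The classification is therefore effective. For tame targets the criterion is algebraic, and we do not give a description in terms of forbidden subgraphs.

\subsection{Connected Inputs}

Some authors require the input to be connected. A graph covers $H$ exactly when all its components do. The classification thus also holds under this convention, with hardness under polynomial-time Turing reductions.

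\section{Conclusion}

Linear equations between pulled-back keys give equality gadgets for every target of minimum degree at least three. With these gadgets, each covering problem is easy, hard for a local reason, or equivalent to an explicit constraint satisfaction problem. Several questions are left open:
\begin{itemize}
\item Which tame targets have Siggers polymorphisms, in graph-theoretic terms?
\item Is there a similar dichotomy for planar inputs? Our gadgets need not be planar.
\item Can the method be adapted to locally injective homomorphisms, where the equations become inequalities?
\end{itemize}

\appendix

\section{Proofs for Section~\ref{sec:tools}}

We write $\widehat G$ for the bipartite double cover of $G$. It has vertices $(v,i)$ and darts $(d,i)$ for $i\in\{0,1\}$, where $(d,i)$ has tail $(\tail(d),i)$ and is paired with $(\bar d,1-i)$. It has neither loops nor semi-edges. When a reduction to a covering problem \emph{rejects}, it outputs a single isolated vertex.

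\subsection{Proof of Lemma~\ref{lem:obedient}: Obedient Maps}

\begin{proof}
Suppose that $H$ has $k>0$ darts of type $t$ from $x$ to $y$. Then it has $k$ darts of type $\bar t$ from $y$ to $x$. Form a bipartite multigraph whose sides are copies of $h^{-1}(x)$ and $h^{-1}(y)$, with one edge for each $t$-dart of $G$ from the first fiber to the second. By obedience, it is $k$-regular. Its sides therefore have the same size, and (a) follows because $H$ is connected.

The condition in (b) is clearly necessary. For sufficiency, group the darts of $G$ by the triples $(x,t,y)$ as above. Reversal exchanges the groups $(x,t,y)$ and $(y,\bar t,x)$. If these triples differ, use K\H{o}nig's theorem to properly color the edges of the bipartite multigraph with the $k$ darts of type $t$ from $x$ to $y$. Map each dart to its color, and its reverse to the reverse of that color. If the triples are equal, then $x=y$ and $t$ is symmetric, and we use the covering $G_{x,t}\to H_{x,t}$. Together these maps form a covering.
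\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:leighton} and~\ref{lem:girth}: Finite Covers}

\begin{proof}[Proof of Lemma~\ref{lem:leighton}]
We follow the presentation of Leighton's construction in~\cite{Neumann}. Let $M$ be a common multiple of all numbers $|B|$ and $|B_t|m_t$. Choose a set $I_B$ of size $M/|B|$ for each block. By~\eqref{eq:count}, we can choose sets $J_t=J_{\bar t}$ of size $M/(|B_t|m_t)$. Choose bijections $\varphi_t\colon\mathbb Z_{m_t}\times J_t\to I_{B_t}$. Choose labelings $\psi$ and $\psi'$ of the darts of $G$ and $G'$ that map each set $D_t(w)$ bijectively to $\mathbb Z_{m_t}$.

The vertices of $X$ are the triples $(w,w',i)$, where $w\in V(G)$ and $w'\in V(G')$ belong to the same block $B$ and $i\in I_B$. The darts are the triples $(d,d',j)$, where $d$ and $d'$ have the same type $t$ and $j\in J_t$. Such a dart is paired with $(\bar d,\bar d',j)$, and its tail is
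\[
\bigl(\tail(d),\ \tail(d'),\ \varphi_t(\psi(d)-\psi'(d'),j)\bigr).
\]
Colors are inherited. If $i=\varphi_t(s,j)$, then the $t$-darts at $(w,w',i)$ are the triples $(d,d',j)$ with $d\in D_t(w)$, $d'\in D_t(w')$ and $\psi(d)-\psi'(d')=s$. Hence both projections are coverings. Since $M$ depends only on $H$, the construction takes polynomial time.

Let $B$ be the block of $v$, and fix $i_0\in I_B$. Make the choices so that $\psi'\circ\pi=\psi$ on $D(v)$, and so that $i_0\in\varphi_t(\{0\}\times J_t)$ for every type $t$ at $v$. Then $u=(v,v',i_0)$ is as required. Part (a) follows from the definition of the pairing.

For (b), orient the two cycles so that $\pi$ maps the forward dart at $v$ to the forward dart at $v'$. Label the forward darts of both cycles by $0$ and the backward darts by $1$. Following the forward darts from $u$ then leaves the third coordinate equal to $i_0$. The length of the resulting $t$-cycle is the least common multiple of two odd numbers.
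\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:girth}]
Number the edges of $\widehat G$ by distinct elements of some $\mathbb Z_q$. On $V(\widehat G)\times\mathbb Z_q$, replace edge number $i$, from a left vertex $v$ to a right vertex $w$, by the edges from $(v,j)$ to $(w,j+i)$ for all $j$. This gives a simple cover of $G$. Every simple graph has a finite cover of girth at least $g$~\cite{Otto}; a self-contained proof appears in the appendix of~\cite{SBGC}. Colors are pulled back.
\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:prune} and~\ref{lem:smooth}: Reducing the Target}

\begin{proof}[Proof of Lemma~\ref{lem:prune}]
Suppose that $H$ has a vertex of degree one and a vertex of larger degree. Since $H$ is connected, each vertex of degree one is adjacent to a vertex of larger degree. The same then holds in every typed graph.

In a typed graph, delete all vertices of degree one together with their edges, and color each remaining vertex by its block. The block determines how many leaves of each type were attached to the vertex, so the operation can be undone. Any graph typed with respect to the new target can be expanded in this way. Coverings restrict to the smaller graphs. Conversely, a covering between the smaller graphs extends to the leaves, one type at a time. Repeat the operation for as long as it applies to the target.
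\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
Let $G$ be typed. If the head of a dart $d$ has degree two, the \emph{successor} of $d$ is the dart at that vertex other than $\bar d$. The successor map is injective, and the type of $d$ determines the type of its successor.

A dart $d_1$ whose tail has degree at least three starts a \emph{thread} $d_1,\dots,d_k$ of successive darts, which ends when the head has degree at least three. The sequence $\bar d_k,\dots,\bar d_1$ is also a thread. Every dart occurs at exactly one position of exactly one thread. This holds in $H$ because $H$ is connected and has a vertex of degree at least three. It holds in $G$ because the sequences of types are the same.

Let $G^*$ have the vertices of degree at least three, colored by their blocks, and the darts at these vertices, colored by their types. Pair $d_1$ with $\bar d_k$. A covering $G\to H$ maps threads to threads, so it restricts to a covering $G^*\to H^*$. Conversely, a covering $f\colon G^*\to H^*$ extends by mapping the $i$-th dart of the thread of $d$ to the $i$-th dart of the thread of $f(d)$. This map commutes with reversal and successor, so it is a covering $G\to H$.

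A semi-edge of $G^*$ comes from a thread that equals its own reverse. Such a thread has odd length, since $d_{i+1}\ne\bar d_i$, and its middle dart is a semi-edge. Thus $G\mapsto G^*$ preserves the absence of semi-edges. Rejecting inputs that are not typed gives the first reduction.

For the second reduction, reject if the input is not $H^*$-typed, or if it has a semi-edge of a color for which $H^*$ has none. Otherwise, subdivide each edge that is not a semi-edge according to the sequence of types determined by its color. Replace each semi-edge by the first half of its thread, ending in a semi-edge. This yields a typed graph $G$ such that $G^*$ is the input, and it does not decrease the girth.
\end{proof}

\section{Proofs for Section~\ref{sec:keys}}

\subsection{Proof of Lemma~\ref{lem:collision}: Collision of Keys}

\begin{proof}
Let $h$ be obedient on $G$, and write $\head_G$ for heads in $G$. Let $\eta$ be a balanced weighting of $X$ that vanishes on $D(u)$. For each vertex $v\ne u$ of $X$, obedience and balance give
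\[
\sum_{d\in D(v)}\eta_d\bigl(h(\head_G(d))\bigr)
=\sum_t\sum_{y\in N_t(h(v))}\eta_{v,t}(y)
=\sum_{d\in D(v)}\eta_{\bar d}(h(v)).
\]
Sum these equations over all $v\ne u$. If a dart $d$ of $X$ is not incident with $u$, its term on the left equals the term of $\bar d$ on the right. If $d=\bar\gamma$ with $\gamma\in D(u)$, its term on the right is zero. What remains is
\[
\sum_{\gamma\in D(u)}\eta_{\bar\gamma}(a_\gamma)=0,
\qquad\text{where } a_\gamma=h(\head_G(\bar\gamma)).
\]
Given distinct $\delta,\delta'\in D(u)$, take the weighting that rigidity provides for $x=a_\delta$. The equation becomes $\one_x(a_\delta)+\one_x(a_{\delta'})=0$. Hence $a_{\delta'}=a_\delta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:good}: Existence of Good Vertices}

\begin{proof}
For each block $B$, fix a set $D_B$ containing $m_t$ darts of each type $t$ with $B_t=B$. A \emph{pattern} for $B$ labels each $t$-dart $d\in D_B$ with a pair of functions $\alpha_d\colon B_{\bar t}\to\F$ and $\beta_d\colon B\to\F$. We require that $\alpha_d=\alpha_t$ depends only on the type, and that
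\begin{equation}\label{eq:pattern}
\sum_{d\in D_B}\beta_d(x)=\sum_t\sum_{y\in N_t(x)}\alpha_t(y)
\qquad\text{for all }x\in B .
\end{equation}
The patterns form a finite vector space $L_B$.

For each $d\in D_B$, the linear map that sends a pattern to $(\alpha_d,\beta_d)$ is surjective. Indeed, $D_B$ contains another dart $d'$, and after choosing all other functions we can solve~\eqref{eq:pattern} for $\beta_{d'}$. Consequently, all possible labels of $d$ occur in equally many patterns.

Let $M$ be a common multiple of the numbers $|L_B|$. For each pattern in $L_B$, create $M|B|/|L_B|$ vertices of block $B$, each with its own copy of $D_B$ labeled by that pattern. The number of $t$-darts with any given label $(\alpha,\beta)$ is
\[
\frac{M\,|B_t|\,m_t}{2^{|B_t|+|B_{\bar t}|}} .
\]
By~\eqref{eq:count}, this is also the number of $\bar t$-darts with label $(\beta,\alpha)$. Pair these two classes of darts by a bijection. If they are the same class, make its darts semi-edges. We obtain a typed graph $Y$. Setting $\eta_d=\alpha_d$ gives $\eta_{\bar d}=\beta_d$, so $\eta$ is a balanced weighting of $Y$ in which every pattern occurs at some vertex.

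Now start with $(X,u)=(G,v)$. Being good consists of finitely many requirements on the darts at $u$. Each requirement, once met, stays met when we pass to a cover and a vertex above $u$. We meet them one at a time.

For a type-preserving bijection $\pi\colon D(u)\to D(x)$, apply Lemma~\ref{lem:leighton} to $X$, $H$ and $\pi$. The projection to $H$ is the required covering.

For a triple $(x,\delta,\delta')$ as in the definition of rigidity, put $\beta_\delta=\beta_{\delta'}=\one_x$ and let all other functions be zero. This satisfies~\eqref{eq:pattern} over $\F$. Hence there is a type-preserving bijection from $D(u)$ to the darts at some vertex of $Y$ that respects these labels. Apply Lemma~\ref{lem:leighton} to $X$, $Y$ and this bijection, and pull back $\eta$ from $Y$.

Finally, apply Lemma~\ref{lem:girth}.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:sparse} and Corollary~\ref{cor:stronger}: Large Girth}

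\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
For each type $t$, fix a typed graph of girth at least $g$ with a $t$-dart whose tail and head are both good. To obtain it, apply Theorem~\ref{thm:good} at the tail of a $t$-dart of $H$, lift the dart, apply the theorem again at its head, and lift the dart once more.

Choose one dart $d$ from each edge of $A$. Lemma~\ref{lem:leighton}, applied to $A$ and the fixed graph for the type of $d$, gives a cover $X_d$ of $A$ of girth at least $g$, with a dart $\delta_d$ above $d$ whose tail and head are good. Let $\widetilde A$ be obtained from the disjoint union of $A$ and all $X_d$ by switching each $d$ with $\delta_d$. This takes polynomial time.

The identity on $A$ and the coverings $X_d\to A$ agree on switched darts, so $\widetilde A$ covers $A$. In particular, $\widetilde A$ covers $H$ if $A$ does. Each $X_d$ is attached to the rest of $\widetilde A$ by exactly two edges, and no edge of $\widetilde A$ has both ends in $V(A)$. Therefore a cycle either lies within some $X_d$, or contains a path in some $X_d$ that joins the ends of $\delta_d$ and avoids its edge. In both cases its length is at least $g$.

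Suppose that $f\colon\widetilde A\to H$ is a covering. Fix $d$, with tail $a$ and head $b$ in $A$. Write $X=X_d$ and $\delta=\delta_d$, and let $u$ and $z$ be the tail and head of $\delta$ in $X$. The graph $\widetilde A$ contains $X-u$, with ends $a$ and $u$. It also contains $X-z$, with ends $b$ and $z$. Lemma~\ref{lem:collision} gives $f(a)=f(u)$ and $f(b)=f(z)$. Hence $f$ is obedient on $X$ with its original pairing. By Lemma~\ref{lem:obedient}(a), every dart of $H$ has exactly $n=|V(X)|/|V(H)|$ preimages among the darts of $X$.

Let $e=f(\delta)$. We claim that $f(\bar\delta)=\bar e$. The darts of $X$ other than $\delta$ and $\bar\delta$ come in pairs on which $f$ commutes with reversal. If $e\ne\bar e$, these pairs contain equally many preimages of $e$ and of $\bar e$, which proves the claim. If $e=\bar e$, they contain an even number of preimages of $e$. In this case $n$ is even: by universality $X$ has a covering to $H$, under which the $n$ preimages of $e$ are paired without fixed points. So the claim holds again.

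In $\widetilde A$, the dart $d$ is paired with $\bar\delta$, and $\bar d$ is paired with $\delta$. Thus $f(d)=e$ and $f(\bar d)=\bar e$. This holds for every edge of $A$, so $f$ restricts to a covering $A\to H$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stronger}]
By considering components, we see that every simple cover of $A$ covers $H$. Such a cover exists by Lemma~\ref{lem:girth}. Coverings preserve the colors computed by color refinement, so $A$ is typed. By Lemma~\ref{lem:prune}, we may assume that $H$ has minimum degree at least two or maximum degree at most one. In the first case, apply Theorem~\ref{thm:sparse} with $g=3$. In the second case, $A$ is simple and covers itself, so it covers $H$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:simulate}: Simulating Constraints}

\begin{proof}
For each block $B$, fix a simple typed graph $X_B$ with a good vertex in block $B$.

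We first describe how to \emph{link} two darts $\delta,\delta'$ of a typed graph. They must lie on distinct edges that are not semi-edges, and their tails $w,w'$ must belong to the same block $B$. Let $s$ and $s'$ be their types. At a vertex of $B$, choose darts of types $s$ and $s'$, distinct if possible, and let $r$ be the type of a further dart. Such a dart exists because the degree is at least three. Then
\begin{equation}\label{eq:third}
D_r(x)\setminus\{e,e'\}\ne\emptyset
\qquad\text{for all }x\in B,\ e\in D_s(x),\ e'\in D_{s'}(x).
\end{equation}
Add two copies $X_1,X_2$ of $X_B$, with good vertices $u_1,u_2$. Choose distinct darts $\alpha_1,\gamma_1$ of types $s,r$ at $u_1$, and distinct darts $\alpha_2,\gamma_2$ of types $s',r$ at $u_2$. Switch $\delta$ with $\alpha_1$, switch $\gamma_1$ with $\gamma_2$, and switch $\alpha_2$ with $\delta'$. The link has two properties.

\emph{Every covering $f$ of the new graph to $H$ satisfies $f(w)=f(w')$.} Some dart at each $u_i$ is left untouched. Hence the ends of $X_1-u_1$ are $w,u_2,u_1$, and the ends of $X_2-u_2$ are $w',u_1,u_2$. Now apply Lemma~\ref{lem:collision}.

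\emph{Every covering $f$ of the old graph to $H$ with $f(w)=f(w')$ extends to the new graph.} Let $x=f(w)$, $e=f(\delta)$ and $e'=f(\delta')$. Choose $e''$ in the set~\eqref{eq:third}. By universality, $X_1$ has a covering with $\alpha_1\mapsto e$ and $\gamma_1\mapsto e''$, and $X_2$ has one with $\alpha_2\mapsto e'$ and $\gamma_2\mapsto e''$. Switched darts have equal images, so together these maps form a covering.

Both arguments remain valid when many links are made on pairwise distinct edges of the old graph.

Now take an instance of $\CSP(\Gamma)$, which we may assume has at least one constraint. Reject if it uses an empty relation, or if some variable occurs in positions belonging to different blocks. Otherwise, take a copy of the appropriate gadget for each constraint. For each occurrence of a variable, take a copy of $X_B$ for the appropriate block, and call its good vertex a \emph{hub}. Link a dart at each hub to the port of its occurrence. Arrange the hubs of each variable in a sequence, and link consecutive hubs. This needs at most three darts at each hub, and these lie on distinct edges.

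A covering of the resulting graph gives all occurrences of a variable the same value. These values satisfy the constraints, by the second property of gadgets. Conversely, a solution gives coverings of the gadgets, by their first property, and of the copies of $X_B$, by universality. These coverings extend over all links. No semi-edges are introduced.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:gadgets}: The Gadgets}

\begin{proof}
For $R_{t,k}$, take a typed graph of girth at least four with a universal vertex $v$ in block $B_t$. Choose distinct $t$-darts $d_1,\dots,d_k$ at $v$. The ports are a further dart at $v$ and, for each $i$, a dart at $\head(d_i)$ other than $\bar d_i$. By the girth condition, the edges of the ports and of the $d_i$ are all distinct. Universality gives the first property of a gadget. The second holds because the edges of the $d_i$ stay intact. For $R'_t$, use the same construction with $k=m_t$ and without the port at $v$.

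For $O_t$, start with $\widehat H$, delete its $t$-edges, and put a loop of type $t$ at every vertex belonging to $B_t$. Choose one such vertex as the root. For each $x\in O_t$ in turn, apply Lemma~\ref{lem:leighton}(b) to the current root and to $x$. We obtain a graph without semi-edges and a root $w$ on an odd $t$-cycle, such that for each $x\in O_t$ some covering maps $w$ to $x$.

As the port, take a dart at $w$ whose type is not $t$. It exists because $m_t=2$ and the degree is at least three. The odd cycle then stays intact. Any covering maps it onto a $t$-component of $H$ with fibers of odd size. That component has no semi-edge, since a semi-edge would induce a perfect matching on a fiber. It is therefore a cycle, and its length is odd. This gives the second property.

For $S_t$, replace the $t$-edges of $\widehat H$ by two semi-edges of type $t$ at every vertex belonging to $B_t$. For each $x\in S_t$, apply Lemma~\ref{lem:leighton}(a) with a bijection that maps a $t$-semi-edge at the current root to one at $x$. The final root has a $t$-semi-edge, and the final graph has no semi-edges of other types. Choose the port as before. The second property holds because coverings map semi-edges to semi-edges.
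\end{proof}

\section{Proofs for Section~\ref{sec:dichotomy}}

\subsection{Proof of Theorem~\ref{thm:wild}: Wild Targets}

\begin{proof}
Membership in NP is clear. Call a pair $(x,t)$ \emph{mixed} if $m_t\ge3$ and $N_t(x)$ contains two different vertices.

\paragraph{Case 1: There is a mixed pair.}
Let $\Gamma$ consist of all relations $R'_t$, and all relations $R_{t,k}$ with $k$ smaller than the degree in $B_t$. The latter include the blocks, for $k=0$. By Theorem~\ref{thm:simulate} and Lemma~\ref{lem:gadgets}, it suffices to prove that $\CSP(\Gamma)$ is NP-hard.

For a type $t$, write $m=m_t$ and define $\Phi_t(x,y_1,\dots,y_m)$ as follows. If $R_{t,m}$ is a relation of $\Gamma$, let $\Phi_t$ be this relation. Otherwise all darts at vertices of $B_t$ have type $t$, and $m\ge3$. In that case, let $\Phi_t$ be the conjunction of $R'_t(y_1,\dots,y_m)$ and the $m$ formulas $R_{t,m-1}(x,\dots)$ that omit one $y_i$. Every tuple of $R_{t,m}$ satisfies $\Phi_t$.

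Suppose that $(x,y_1,\dots,y_m)$ satisfies $\Phi_t$ but is not in $R_{t,m}$. Some $y$ then occurs more often among the $y_i$ than its multiplicity $a$ in $N_t(x)$. If $a\le m-2$, one of the conjuncts $R_{t,m-1}$ fails. Hence $a=m-1$, and all $y_i$ equal $y$. The conjunct $R'_t$ then gives a vertex $x'$ with $m$ darts of type $t$ to $y$.

Accordingly, call $x$ \emph{exceptional} if all its darts have one type $t$, exactly $m_t-1$ of them lead to some vertex $y$, and some vertex $x'$ has $m_t$ darts of type $t$ to $y$. We have shown that $\Phi_t$ agrees with $R_{t,m_t}$ whenever its first argument is not exceptional. If $x$ is exceptional, then $N_{\bar t}(y)$ contains each of the distinct vertices $x,x'$ at least twice. So $(y,\bar t)$ is mixed, and $y$ is not exceptional.

Let $\varphi$ be an idempotent endomorphism of $\Gamma$ onto a core with domain $C$. It preserves every $\Phi_t$, so it is obedient at each vertex whose image is not exceptional. We claim that there is a mixed pair $(z,s)$ such that $z\in C$, the vertex $z$ is not exceptional, and all elements of $N_s(z)$ lie in $C$.

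If $C$ contains no exceptional vertex, then $\varphi$ is obedient. By Lemma~\ref{lem:obedient}(a), it is surjective. So $C=V(H)$, and any mixed pair will do. Otherwise, let $x\in C$ be exceptional, with $t$, $m=m_t$ and $y$ as above. The map $\varphi$ fixes $x$ and preserves $R_{t,m-1}$, so $x$ has $m-1\ge2$ darts to $\varphi(y)$. Hence $\varphi(y)=y$. Since $y$ is not exceptional, $\varphi$ is obedient at $y$, and so every element of $N_{\bar t}(y)$ lies in its image. The pair $(y,\bar t)$ proves the claim.

In the core with constants, the formula $\Phi_s(z,\dots)$ defines the set of all orderings of $N_s(z)$. Choose a three-element submultiset of $N_s(z)$ whose elements are not all equal, and substitute the remaining elements as constants. This defines the set of all orderings of the submultiset. If the submultiset has two distinct values, this is the relation of positive $1$-in-$3$-SAT, which is NP-complete~\cite{Schaefer}. If it has three, a projection defines inequality on three values, which gives $3$-colorability. Thus $\CSP(\Gamma)$ is NP-hard.

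\paragraph{Case 2: There is no mixed pair.}
Some vertex then has two semi-edges of a type $t$ with $m=m_t\ge3$. This type is symmetric. Each $t$-component of $H$ is a single vertex, or consists of two vertices joined by $m$ edges. Let $P$ be the set of vertices that form a $t$-component on their own. Choose $x_0\in P$ with the largest number $b$ of $t$-semi-edges, and let $F(b,c)$ be its component. We have $b\ge2$ and $b+2c\ge3$, so $b+c\ge3$. By Theorem~\ref{thm:onevertex}, it is NP-hard to decide whether a simple $m$-regular graph $Z$ covers $F(b,c)$.

We may assume that $Z$ is connected, since we can treat its components separately and take the disjoint union of the results. Take one copy of $\widehat H$ for each vertex of $Z$, and delete the $t$-edges above $P$. For each vertex of $\widehat H$ above $P$, join its copies by $t$-edges so that they form a copy of $Z$. The resulting graph $G$ is typed and has no semi-edges.

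Suppose that $Z$ covers $F(b,c)$. Two disjoint perfect matchings form a spanning union of cycles, which covers a loop. Hence $Z$ covers every $F(b',c')$ of degree $m$ with $b'\le b$. By Lemma~\ref{lem:obedient}(b), the projection from $V(G)$ to $V(H)$ extends to a covering.

Conversely, let $f\colon G\to H$ be a covering. If $Z$ is bipartite, then it is $m$-edge-colorable, and so it covers $F(b,c)$. Otherwise, $f$ maps each copy of $Z$ to a vertex of $P$. These copies have $2|P||V(Z)|$ vertices in total, and every fiber of $f$ has size $2|V(Z)|$. So they make up all of $f^{-1}(P)$, and one of them is mapped to $x_0$. Thus $Z$ covers $F(b,c)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tame}: Tame Targets}

\begin{proof}
Since $\min(m_t,2)<3$, the reductions from the CSPs follow from Theorem~\ref{thm:simulate} and Lemma~\ref{lem:gadgets}.

For the other direction, let $G$ be an input. Answer no if it is not typed. Next, consider a symmetric type $t$ with $m=m_t\ge3$, and let $F_t=F(m\bmod2,\lfloor m/2\rfloor)$. By tameness, each $t$-component of $H$ is $F_t$ or consists of two vertices joined by $m$ edges. Both cover $F_t$. We may therefore answer no unless every $t$-component of $G$ covers $F_t$. By Theorem~\ref{thm:onevertex}, this can be tested in polynomial time.

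If $G$ passes these tests, introduce a variable for each of its vertices. For each vertex $v$ and each type $t$ at $v$, put $k=\min(m_t,2)$, and impose $R_{t,k}$ on $v$ and the heads of every $k$ distinct $t$-darts at $v$. These constraints say exactly that the assignment $h$ is obedient. This is immediate for $m_t\le2$. For $m_t\ge3$, it holds because $N_t(x)$ has only one distinct element. For each cyclic $t$, also impose $O_t$ on the vertices of odd $t$-cycles, and $S_t$ on the vertices with a $t$-semi-edge. As shown in the proof of Lemma~\ref{lem:gadgets}, every covering satisfies these constraints.

Conversely, let $h$ be a solution. We check the condition of Lemma~\ref{lem:obedient}(b). If $H_{x,t}$ has at most one dart, the condition holds automatically. Otherwise, by tameness, $H_{x,t}$ is an entire $t$-component, and $G_{x,t}$ is a union of $t$-components. There are three cases.
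\begin{itemize}
\item If $m_t\ge3$, then $H_{x,t}=F_t$, and the condition has already been tested.
\item If $H_{x,t}=F(0,1)$, then $x\notin S_t$. So all components of $G_{x,t}$ are cycles, and these cover a loop.
\item If $H_{x,t}=F(2,0)$, then $x\notin O_t$. So all components of $G_{x,t}$ are even cycles or open paths. These cover $F(2,0)$ by alternating between the two semi-edges.
\end{itemize}
Thus $h$ extends to a covering.

It remains to express the answer no as a CSP instance. If the CSP has an unsatisfiable instance, output a fixed one. In the degenerate case in which all instances are satisfiable, the covering problem is in P by the above. To cover this case formally, we regard the empty unary relation as part of $\Gamma_H$; this affects neither the complexity of the CSP nor the polymorphisms. This proves (a).

If $G$ has no semi-edges, then no constraint $S_t$ is imposed, which proves (b). For (c), note that $S_t$ was needed only to exclude loops. If $H$ has no loop of type $t$, omit these constraints. If $H$ has no semi-edge of type $t$, answer no whenever $G$ has one.
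\end{proof}

\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:strong}: The Classification}

\begin{proof}
By Lemmas~\ref{lem:prune} and~\ref{lem:smooth}, either \Cov{H} is in P for arbitrary inputs, or we may replace $H$ by its reduced form. If this is wild, apply Theorem~\ref{thm:wild}. If it is tame, apply Theorems~\ref{thm:tame} and~\ref{thm:BZ}. This gives a dichotomy for arbitrary inputs, and a dichotomy for inputs without semi-edges. Theorem~\ref{thm:sparse} turns hardness for inputs without semi-edges into hardness for inputs of girth at least $g$. Returning to the original target only subdivides edges and attaches trees, so the girth bound is kept. This proves Theorem~\ref{thm:main}.

For Corollary~\ref{cor:strong}, only tame reduced forms remain to be considered. Under the hypothesis, Theorem~\ref{thm:tame}(c) applies. If $\CSP(\Gamma_H)$ is in P, then so is \Cov{H} for arbitrary inputs. Otherwise \Cov{H} is NP-complete for simple inputs, as above. Finally, the reduced form of a graph without semi-edges has no semi-edges.
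\end{proof}

\subsection{Proof of Theorem~\ref{thm:counter}: The Counterexample}

\begin{proof}
The graph $H_0$ has five blocks. These are $\F^2$, the inner vertices of the paths with $i=1$, the inner vertices of the paths with $i=2$, the middle vertices of the paths with $i=3$, and their remaining inner vertices. Its reduced form $H$ therefore has the single block $\F^2$ and four cyclic types $t_0,\dots,t_3$. For $i\ge1$, the $t_i$-edges form the $4$-cycle on the pairs with $\ell_i(x)\ne\ell_i(y)$. The loop and the semi-edges have type $t_0$. So $H$ is tame.

Let $k_i$ be the nonzero vector in the kernel of $\ell_i$. The nonempty relations of $\Gamma_H$ are
\begin{align*}
R_{t_i,2}&=\{(x,y,z):\ell_i(y)=\ell_i(x)+1,\ z=y+k_i\}\qquad(i=1,2,3),\\
R_{t_0,2}&=\{(x,x,x):x\in\F^2\},\qquad O_{t_0}=\{0\}.
\end{align*}
All are affine over $\F$, so $\CSP(\Gamma_H)$ can be solved by Gaussian elimination.

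The structure $\Gamma_H^+$ also contains $S_{t_0}=\F^2\setminus\{0\}$. Projecting $R_{t_i,2}$ defines $\ell_i(x)\ne\ell_i(y)$, and composing this relation with itself defines $\ell_i(x)=\ell_i(y)$. Together with $O_{t_0}$, it defines $\ell_i(x)=0$. Since $\ell_1+\ell_2+\ell_3=0$, for $\{i,j,k\}=\{1,2,3\}$ we have
\[
\ell_i(x)=\ell_j(y)\iff
\exists z\,\bigl(\ell_k(z)=0\ \wedge\ \ell_i(z)=\ell_i(x)\ \wedge\ \ell_j(z)=\ell_j(y)\bigr).
\]

A vector $x$ is nonzero if and only if exactly one of $\ell_1(x),\ell_2(x),\ell_3(x)$ is zero, and all three possibilities occur. Given an instance of positive $1$-in-$3$-SAT, introduce a variable $x_K\in S_{t_0}$ for each clause $K$. Interpret $\ell_i(x_K)=0$ as saying that the $i$-th variable of $K$ is true. Whenever position $i$ of $K$ and position $j$ of $L$ hold the same variable, impose $\ell_i(x_K)=\ell_j(x_L)$. The resulting instance is satisfiable exactly when the original one is. Hence $\CSP(\Gamma_H^+)$ is NP-complete.

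The theorem now follows from Theorem~\ref{thm:tame} and Lemma~\ref{lem:smooth}.
\end{proof}

\end{document}
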